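\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bX}{\mathbf X}
\newcommand{\bx}{\mathbf x}
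\newcommand{\sd}{\mathsf d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{Asymptotic Stability of Algebraic Spirals and\\ Inviscid Damping of Large, Rough Vortices\\ for the 2-D Incompressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that self-similar algebraic spirals attract solutions of the two-dimensional incompressible Euler equations that are not self-similar. Our initial vorticities are $m$-fold symmetric, analytic in the radius, and only measures in the angle. Their mean angular velocity is strictly monotone and may be singular at the center. For large $m$, and with no smallness assumption, we construct a global solution whose angular and radial velocities converge to those of a circular flow at the rates $t^{-1}$ and $t^{-2}$. If the datum is asymptotically homogeneous, the rescaled solution converges to a self-similar spiral. Vortex sheets are included. For small and slowly varying data, $m\geq3$ suffices.
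\end{abstract}

\section{Introduction}
This paper concerns the long-time behavior of solutions to the 2-D incompressible Euler equations
\begin{equation}\label{eq:euler}
\left\vert\begin{array}{l}\del_tu+u\cdot\nabla u+\nabla P=0,\qquad \nabla\cdot u=0,\\ u(t=0)=u_0.\end{array}\right.
\end{equation}
We write $\omega=\del_1u_2-\del_2u_1$ for the vorticity and $(r,\theta)$ for the polar coordinates of $\bx\in\R^2$. A divergence-free field $u\in C([0,\infty);L^2_\loc)$ is a \emph{weak solution} if
\begin{equation}\label{eq:weak}
\frac{d}{dt}\int u\cdot\nabla^\perp\eta\,d\bx=\int(u\otimes u):\nabla\nabla^\perp\eta\,d\bx\qquad\text{for all }\eta\in C_c^\infty(\R^2).
\end{equation}
Since Kaden \cite{Kad31}, the roll-up of vorticity around a center has been modeled by \emph{self-similar solutions}
\begin{equation}\label{eq:ss}
u(t,\bx)=t^{\mu-1}U_*(t^{-\mu}\bx),\qquad \omega_0=r^{-\frac1\mu}\mathring\omega(\theta),\qquad \mu>\tfrac12,
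\end{equation}
which wind each ray into an algebraic spiral $\theta\approx c\,t\,r^{-1/\mu}$. The model is meant to describe flows whose data are not exactly homogeneous. Whether it does so is a question of stability. The question is delicate, because the core of a spiral consists of infinitely many thin shear layers, each exposed to the Kelvin--Helmholtz instability.

\subsection{Algebraic spirals and main result}
The existence of spirals was proved by Elling \cite{Ell13,Ell16}, and extended by Shao--Wei--Zhang and by Choi.

\begin{theorem}[\cite{Ell16,SWZ25,Cho25}]\label{thm:known}
Let $\mathring\omega\in L^1$ be $m$-fold symmetric with mean $1$. A self-similar spiral solution \eqref{eq:ss} exists in each of the following cases, where $\varepsilon=\varepsilon(\mu)>0$ is small:
\begin{itemize}
\item $\mu>\frac23$, $\sum_{n\neq0}|\hat{\mathring\omega}_n|\leq M$, and $m\geq m_0(\mu,M)$ \cite{Ell16};
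\item $\mu>\frac12$, $m\geq2$, and $\norm{\mathring\omega-1}_{L^1}\leq\varepsilon m^{1/2}$ \cite{SWZ25};
\item $\mu>1$, $m=1$, and $\sum_{n\neq0}|n|^{-1/2}|\hat{\mathring\omega}_n|\leq\varepsilon$ \cite{Cho25}.
\end{itemize}
\end{theorem}

Spiral vortex sheets with many arms were constructed in \cite{SWZ26}, and self-similar weak solutions with large data in \cite{Cho26a,HQSZa}. All these results concern exactly homogeneous data. The stability results that we know of are linear and concern the radial power-law vortex \cite{CZ19,BC26}.

We treat the nonlinear Cauchy problem without homogeneity. Given $\omega_0$, let $\bar\omega(r)$ be its angular mean, and put
\[
\Omega(r)=\frac1{r^2}\int_0^r\bar\omega(r')\,r'dr',\qquad \gamma=-r\Omega'=2\Omega-\bar\omega,\qquad g=\frac{\omega_0-\bar\omega}{\gamma}.
\]
These are the mean angular velocity, the mean shear, and the non-radial vorticity in units of the shear. Let $S_\varrho=\{|\arg r|<\varrho\}$, on the Riemann surface of $\log r$. Measures on $\T=\R/2\pi\Z$ carry the total variation norm $\norm{\cdot}_1$, normalized by $\norm{1}_1=1$.

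\begin{definition}
The vorticity $\omega_0$ is \emph{$\varrho$-regular} if
\begin{itemize}
\item $\bar\omega(r)=O(r^{-\alpha})$ as $r\to0$, for some $\alpha\in(0,2)$;
\item $\gamma>0$, and $\gamma$ extends to a holomorphic function on $S_\varrho$ without zeros, with $|r\gamma'/\gamma|\leq1/\varrho$;
\item $r\mapsto g(r,\cdot)$ extends to a holomorphic measure-valued map on $S_\varrho$, with $\norm g\triangleq\sup_{S_\varrho}\norm{g(r,\cdot)}_1<\infty$.
\end{itemize}
\end{definition}
The case $\gamma<0$ reduces to this one by a reflection.

\begin{mainthm}
For every $K\geq1$ there are $\delta,C>0$ with the following property. Let $\omega_0$ be $\varrho$-regular and $m$-fold symmetric, with
\begin{equation}\label{eq:hyp}
m\geq3,\qquad m\varrho\geq\delta^{-3},\qquad \norm g\leq\min\{K,\delta m\}.
\end{equation}
Then there are a global $m$-fold symmetric weak solution $u$ of \eqref{eq:euler} with initial vorticity $\omega_0$, and a strictly decreasing function $\Omega_\infty(r)$, such that:
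\begin{itemize}
\item (inviscid damping) For every $t\geq0$ and almost every $\bx$,
\begin{equation}\label{eq:damp}
|u^\theta-r\Omega_\infty(r)|\leq\frac Cm\,\frac{r\gamma(r)}{1+t\gamma(r)},\qquad |u^r|\leq\frac Cm\,\frac{r\gamma(r)}{(1+t\gamma(r))^2}.
\end{equation}
\item (roll-up) There are real-analytic curves $\Sigma_t(\theta_0)=\{\theta=\theta_0+\beta(t,r,\theta_0)\}$ with $|\beta-t\Omega_\infty(r)|\leq C/m$ along which the vorticity is arranged. If $g$ takes values in $L^1(\T)$, then $\omega$ is transported by an area-preserving flow of $u$ that maps the ray $\{\theta=\theta_0\}$ onto $\Sigma_t(\theta_0)$. In general, if $\omega_0$ is supported on a closed union of rays, then $\omega(t)$ is carried by the corresponding curves.
\item (self-similar asymptotics) Suppose that $r^{1/\mu}\omega_0(r,\cdot)\to\mathring\omega$ in total variation as $r\to\infty$, where $\mu>\frac12$ and $\mathring\omega$ has positive mean. Then
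\begin{equation}\label{eq:attr}
t^{1-\mu}u(t,t^\mu\,\cdot)\to U_*\quad\text{in }L^2_\loc(\R^2)\quad\text{as }t\to\infty.
\end{equation}
Here $U_*$ is the profile of a self-similar spiral solution \eqref{eq:ss}, and it depends on $\omega_0$ only through $\mu$ and $\mathring\omega$. The same holds with $r\to0$ and $t\to0$ in place of $r\to\infty$ and $t\to\infty$.
\end{itemize}
\end{mainthm}

For given $\varrho$ and $\norm g$, condition \eqref{eq:hyp} holds for all large $m$. This is Elling's regime, and there the spirals are asymptotically stable under large non-radial perturbations.

\begin{cor}\label{cor:stab}
Given $\mu>\frac12$, $M\geq1$, and $\varrho>0$, there is $m_0$ such that the following holds for $m\geq m_0$. Let $\omega_0=r^{-1/\mu}(\mathring\omega(\theta)+\tilde\omega(r,\theta))$, where both terms are real and $m$-fold symmetric, and $\mathring\omega$ is a measure with mean $1$ and $\norm{\mathring\omega}_1\leq M$. Suppose that $\tilde\omega$ is holomorphic in $r\in S_\varrho$, with $\norm{\tilde\omega(r,\cdot)}_1\leq M$ and with angular mean of modulus at most $\frac1{8\mu}$. If $\norm{\tilde\omega(r,\cdot)}_1\to0$ as $r\to+\infty$, then the Main Theorem applies, and the solution converges in the sense of \eqref{eq:attr} to the spiral with datum $r^{-1/\mu}\mathring\omega$.
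\end{cor}

\noindent\textit{Remark 1} (vortex sheets). Take $\Omega=r^{-\alpha}(1+r)^{\alpha-\alpha'}$ with $0<\alpha<2$ and $0<\alpha'\leq2$, and concentrate the corresponding vorticity on $m$ equally spaced rays. Then $\gamma=\Omega\,\frac{\alpha+\alpha'r}{1+r}$ and $\bar\omega/\gamma$ is bounded on $S_{\pi/2}$, so the theorem applies for large $m$. The sheets remain analytic curves away from the center for all time. They start as a self-similar spiral with $\mu=1/\alpha$. If $\alpha'<2$, they end as a different one with $\mu=1/\alpha'$. If $\alpha'=2$, their total circulation is finite.

\smallskip\noindent\textit{Remark 2} (bounded vorticity). The solution satisfies $|u|=O(r^{1+1/\varrho})=o(r^{m-1})$ at infinity. By Liouville's theorem, an $m$-fold symmetric divergence-free field with this growth is determined by its vorticity. Hence, when $\omega_0\in L^1\cap L^\infty$, our solution is the unique solution of Yudovich \cite{Yud63}. An example is $\omega_0=e^{-r^2}(1+r^2f(m\theta))$, with any $f\in L^\infty(\T)$ of mean zero and $m$ large.

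\smallskip\noindent\textit{Remark 3} (scope). For homogeneous data one can take $\varrho=\mu$, so every $m\geq3$ is allowed if $\mu$ is large and $g$ is small. The cases $m=1,2$, and thus the asymmetric spirals of \cite{Cho25}, are not covered. For unbounded vorticity, the theorem describes the solution selected by our construction, which depends continuously on the datum (Section~\ref{subsec:meas}). We do not claim uniqueness among all weak solutions. In particular, we have not proved that $U_*$ equals the profile of Theorem~\ref{thm:known} when both are defined.

\subsection{Mixing and instability in ideal flows}
\subsubsection{Inviscid damping}
Nonlinear inviscid damping was established by Bedrossian and Masmoudi \cite{BM15} near Couette flow, and later near monotone shear flows \cite{IJ23,MZ24} and near a point vortex \cite{IJ22a}. These theorems concern small, Gevrey-smooth perturbations. See \cite{HIZ26,GL26} for recent work on boundaries and on low regularity. The linear theory of smooth vortices is developed in \cite{BCV19,IJ22b}, and \eqref{eq:damp} has the powers of $t$ found there. The known obstruction at low regularity is the chain of nonlinear echoes \cite{DM23,DZ21}. Our proof controls it by regularity across the shear alone.

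\subsubsection{Vortex sheets}
Analytic sheets exist for a short time \cite{SSBF81}, and they are limits of thin layers \cite{BP92}. Global sheets near the flat one were found by Duchon and Robert \cite{DR88}, for data on a stable manifold. Moore \cite{Moo76} argued formally that stretching can suppress the Kelvin--Helmholtz instability. Remark 1 confirms this for spirals with many arms.

\subsubsection{Non-uniqueness}
One motivation for studying spirals was non-uniqueness with unbounded vorticity. This has recently been obtained by other mechanisms \cite{Cho26b,Coi26,HQSZb}, which is a reason for the caution in Remark 3.

\section{Euler Equations in Adapted Coordinates}\label{sec:2}
Until Section~\ref{subsec:meas}, we assume that $g$ takes values in $L^1$. Set
\[
s=m\log r,\qquad \vartheta=m\theta\in\T,\qquad \eps=\tfrac2m\leq\tfrac23,\qquad v=m\Omega,
\]
and regard $v,\gamma,g$ as functions of $(s,\vartheta)$. Then $v'=-\gamma$ and $\omega_0=\eps v+\gamma(g-1)$. With $\kappa=\gamma'/\gamma$, condition \eqref{eq:hyp} gives
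\begin{equation}\label{eq:data}
|\kappa|\leq\delta^3\ \text{ and }\ \norm{g(s)}_1\leq\norm g\leq K\quad\text{for }|\Im s|<\delta^{-3},\qquad (\eps+\delta)\norm g\leq3K\delta.
\end{equation}
Up to a common constant, the area form is $e^{\eps s}ds\wedge d\vartheta$ and the velocity one-form is $u^\flat=e^{\eps s}(\dot s\,ds+\dot\vartheta\,d\vartheta)$. Thus $du^\flat=\omega\,e^{\eps s}ds\wedge d\vartheta$.

Elling describes a self-similar flow by the initial angle of a particle and the angle through which it has turned \cite{Ell13}. These variables make sense for any flow map with a twist, whether or not it is self-similar. They degenerate at $t=0$, so we measure the current angle from a fixed logarithmic spiral, that is, we use $\Theta=\vartheta-s$.

Our coordinates are $(x,\phi)\in\R\times\T$. Write
\[
T=1+t\gamma(x),\qquad \del=\del_x,\qquad \del_\kappa=\del+\eps+\kappa,\qquad \cD=\frac T\gamma\del_t.
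\]
Let $\av f$ be the mean of $f$ in $\phi$, let $f_{\neq}=f-\av f$, and let $\del_\phi^{-1}$ be the inverse of $\del_\phi$ on functions of mean zero. The unknowns are two real functions $b,c$ of $(t,x,\phi)$ that vanish at $t=0$. They will be smooth in $x$, $C^1$ in $t$, and only continuous in $\phi$, so derivatives in $\phi$ are distributional. Put $a=b-Tc$. At time $t$, the label $(x,\phi)$ denotes the particle that started at $(s_0,\phi)$ and is now at $(s,\vartheta)$, where
\begin{equation}\label{eq:coord}
e^{\eps s_0}=e^{\eps x}(1+\eps b),\qquad e^{\eps s}=e^{\eps x}(1+\eps a),\qquad \Theta=\vartheta-s=\phi+tv(x)-x.
\end{equation}
We abbreviate
\begin{equation}\label{eq:abbr}
R=1+\eps a,\quad J=1+(\del+\eps)b,\quad L=\frac1T(\del+\eps)(Tc),\quad p=\cD b,\quad q=(\cD+1)c.
\end{equation}

\subsection{Incompressibility and transport of vorticity}
In the variables $(x,\Theta)$, the partial derivatives are $\del+T\del_\phi$ and $\del_\phi$. The area elements at the initial and current positions are therefore $e^{\eps x}J\,dx\,d\phi$ and $e^{\eps x}(J-TL+T\del_\phi a)\,dx\,d\phi$. So the motion preserves area exactly when $\del_\phi a=L$, and in that case
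\begin{equation}\label{eq:ds}
e^{\eps s}ds=e^{\eps x}(J\,dx+L\,d\Theta).
\end{equation}
Since $\del_t(Tc)=\gamma q$, we have $\cD a=p-Tq$ and $\cD L=\del_\kappa q-L$. Hence $\del_\phi a=L$ is equivalent to
\begin{equation}\label{eq:div}
(\del_\kappa+T\del_\phi)q-\del_\phi p=L.
\end{equation}

Along a particle path, $\phi$ and $s_0$ are constant. Thus $\dot x=-\gamma w/T$, where $w=p/J$. Differentiating $\Theta$ and $e^{\eps s}=e^{\eps s_0}-\eps e^{\eps x}Tc$ along the path gives
\begin{equation}\label{eq:vel}
\dot s=\gamma(x)\nu,\qquad \dot\vartheta=v(x)+\gamma(x)(w+\nu),\qquad \nu\triangleq\frac{wL-q}{R}.
\end{equation}
By \eqref{eq:ds}, $u^\flat=v(x)e^{\eps s}d\vartheta+\gamma e^{\eps x}(Y\,d\Theta+Z\,dx)$, where
\begin{equation}\label{eq:YZ}
Y=R(w+\nu)+L(w+2\nu),\qquad Z=J(w+2\nu),\qquad\text{so that}\quad w=\frac{RY+(R+2L)q}{R^2+2RL+2L^2}.
\end{equation}
Moreover $d(v(x)e^{\eps s}d\vartheta)=e^{\eps x}(\eps vJ-\gamma(R+L))\,dx\wedge d\Theta$. The transport law $\omega=\omega_0(s_0,\phi)$ therefore reads
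\begin{equation}\label{eq:curl}
(\del_\kappa+T\del_\phi)Y-\del_\phi Z=F\triangleq GJ+R+L,\qquad G(x,\phi,b)\triangleq\frac{\omega_0(x+\eps^{-1}\log(1+\eps b),\phi)-\eps v(x)}{\gamma(x)}.
\end{equation}
We look for solutions with $\av q=0$, and set $h=\av Y$ and $U=Y_{\neq}+\ii q$. Equation \eqref{eq:div} and the mean-zero part of \eqref{eq:curl} are the imaginary and real parts of
\begin{equation}\label{eq:U}
\cL U=F_{\neq}+\ii L+\del_\phi\cN,
\end{equation}
where
\[
\cL\triangleq\del_\kappa+(t\gamma-\ii)\del_\phi,\qquad \cN\triangleq(Z-Y+q)+\ii(Jw-Y-q).
\]
The expression $\cN$ is linear in $(Y,q)$, and it vanishes when $R=J=1$ and $L=0$. Its coefficients contain no explicit factor of $t$. Also, $\omega_0$ is never differentiated in $\phi$. These two facts are what the coordinates are for.

\subsection{The angular mean}
Let $\Phi=\int_0^bG(x,\phi,b')\,db'$. Then $\gamma e^{\eps x}\Phi=\int_x^{s_0}(\omega_0(s',\phi)-\eps v(x))e^{\eps s'}ds'$, and differentiating in $x$ gives $\del_\kappa\Phi=GJ+1-g+\eps b$. Next, $\cD\Phi=GJw=(F-R-L)w$, and $(R+L)w=Y+q-L(w+2\nu)$. Since $\av g=\av q=\av L=0$ and $\av a=\av b$, we obtain
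\begin{equation}\label{eq:kelvin}
\del_\kappa\av\Phi=\av F,\qquad \cD\av\Phi=\av{Fw}-h+\av{L(w+2\nu)}.
\end{equation}
The mean of \eqref{eq:curl} is $\del_\kappa h=\av F$. It holds if $h=\av\Phi$, which is Kelvin's circulation theorem. That identity does not show the decay of $h$. We impose instead the evolution equation
\begin{equation}\label{eq:H}
(\cD+1)h=\av w\,\del_\kappa h+\av{F_{\neq}w}+\av{L(w+2\nu)},
\end{equation}
and recover $h=\av\Phi$ afterwards.

\subsection{Organization of the paper}
For $\iota\in\{0,1\}$, let $(\cD+\iota)^{-1}P=T^{-\iota}\int_0^tT^{\iota-1}\gamma P\,dt'$. Consider triples $\bX=(U,H,p)$, where $U$ is complex with mean zero, $H$ is real and independent of $\phi$, and $p$ is real. From $\bX$ we define
\[
h=(\cD+1)^{-1}H,\quad Y=h+\Re U,\quad q=\Im U,\quad b=\cD^{-1}p,\quad c=(\cD+1)^{-1}q.
\]
We define $J$ and $L$ by \eqref{eq:abbr}, and $R=1+\eps a$ with $a=\av b+\del_\phi^{-1}L$. We define $w$ by the last formula in \eqref{eq:YZ}, and then $\nu,Z,F,\cN$ as above. Finally, let
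\begin{equation}\label{eq:map}
\mathcal T(\bX)=\Big(\cL^{-1}(F_{\neq}+\ii L+\del_\phi\cN),\ \ \av w\,\del_\kappa h+\av{F_{\neq}w}+\av{L(w+2\nu)},\ \ Jw\Big).
\end{equation}

\begin{theorem}\label{thm:fix}
Let $\norm\bX$ be the norm of Definition~\ref{def:spaces}, which depends on a parameter $N$. If $N=N(K)$ is large and $\delta=\delta(K,N)$ is small, then $\mathcal T$ has exactly one fixed point with $\norm\bX\leq\delta^{1/2}$. It satisfies $\norm{\bX-\mathcal T^n(0)}\leq C_N\delta\,2^{-n}$ for all $n\geq0$.
\end{theorem}

Section~\ref{sec:3} introduces the function spaces. Section~\ref{sec:4} estimates $\cL^{-1}$ and $(\cD+\iota)^{-1}$. Section~\ref{sec:5} proves Theorem~\ref{thm:fix} and deduces the Main Theorem.

Two features of the norms are adapted from earlier work. Measuring functions by their Taylor series with a shrinking radius is a Cauchy--Kovalevskaya device, used for Landau damping in \cite{MV11,GNR21}. A Fourier weight that decreases at the resonant times is an idea of \cite{BM15}. In our coordinates this weight need not depend on the angular frequency, and the resulting space is an algebra. The radius of analyticity is of order $(\log T)/T$. This is large enough to pay for the echoes, and it varies slowly enough in $x$ for $\cL$ to be inverted on all scales at once.

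\smallskip\noindent\textit{Notation}. The constants in $C$, $\lesssim$, and $O(\cdot)$ depend only on $K$, and $C_N$ depends only on $K$ and $N\geq10$. We always assume that $\delta$ is small in terms of $K$ and $N$.

\section{Function Spaces}\label{sec:3}
For $T\geq1$ and $\zeta\in\R$, put $|\zeta|_*=1+|\zeta|$ and
\[
\lambda=\frac{2+\log T}{\delta T},\qquad \sd=\min\Big\{T,\ \min_{l\in\Z\setminus\{0\}}\big(|l|+|\zeta+lT|\big)\Big\},\qquad \Gamma=\frac{|\zeta|_*}{\sd},
\]
\[
k_0=\delta+|\zeta|,\qquad k=\eps+k_0\leq|\zeta|_*.
\]
The function $\lambda$ decreases in $T$, the function $T\lambda$ increases, and $\int_1^\infty\delta\lambda\,dT/T=3$. The function $\sd\geq1$ is $1$-Lipschitz in $\zeta$ and equals $T$ at $\zeta=0$. Hence
\begin{equation}\label{eq:d}
\sd(\zeta+\zeta')\leq\sd(\zeta)|\zeta'|_*,\qquad 1/\sd\leq|\zeta|_*/T.
\end{equation}
Fix $\eta\in C_c^\infty((-\frac12,\frac12);[0,1])$ with $\eta=1$ on $[-\frac14,\frac14]$, and define
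\[
\Lambda(T,\zeta)=\frac1T+\sum_{l\geq1}\eta\Big(\frac{|\zeta|}T-l\Big)\arsinh\Big(\frac{|\zeta|}l-T\Big).
\]

\begin{lemma}\label{lem:weight}
There is an absolute constant $C_0\geq1$ such that
\begin{enumerate}
\item[(a)] $|\Lambda(T,\zeta+\zeta')-\Lambda(T,\zeta)|\leq C_0\log|\zeta'|_*$;
\item[(b)] $|((T-1)\del_T+\zeta\del_\zeta)\Lambda|\leq C_0$;
\item[(c)] $T\del_T\Lambda\leq-\Gamma/C_0+C_0\delta\lambda|\zeta|$.
\end{enumerate}
\end{lemma}
\begin{proof}
At most one term of the sum is nonzero. For that term put $\tau=|\zeta|/l-T$. Then $|\zeta|\leq2lT$, $|\tau|\leq T/(2l)$, and $|\arsinh\tau|\leq\log(1+T/l)$.

(a) If $|\zeta'|\geq T$, use the last bound. Otherwise, integrate
\[
|\del_\zeta\Lambda|\lesssim\frac1{1+\operatorname{dist}(\zeta,T\Z)}+\frac{\log(1+T)}T,
\]
and use $|\zeta'|T^{-1}\log(1+T)\leq\log(1+|\zeta'|)$, which follows from concavity.

(b) The vector field sends $|\zeta|/T$ to $|\zeta|/T^2\leq2l/T$, and it sends $\tau$ to $\tau+1$. The resulting terms are $O(\frac lT\cdot\frac Tl)$ and $O(|\tau+1|/\sqrt{1+\tau^2})$. The contribution of $1/T$ is bounded as well.

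(c) Differentiation gives
\[
T\del_T\Lambda\leq-\frac1T-\frac{\eta\,T}{\sqrt{1+\tau^2}}+C\frac{|\zeta|\log(1+T)}{T}.
\]
If $\sd\geq T/4$, then $\Gamma\leq4/T+4|\zeta|/T$, and (c) follows. Otherwise $\sd=l(1+|\tau|)$, $\eta=1$, and $|\zeta|_*\leq3lT$. Then $\Gamma\leq3T/\sqrt{1+\tau^2}$, and (c) follows again.
\end{proof}

Our main weights are
\[
A=|\zeta|_*^{2C_0N+3}e^{N\Lambda},\qquad A_-=A/|\zeta|_*.
\]
By Lemma~\ref{lem:weight}(a), $A_-\geq|\zeta|_*^{C_0N+2}$. Together with Lemma~\ref{lem:weight}(a) and \eqref{eq:d}, this gives
\begin{equation}\label{eq:tameweight}
(\sigma A)(\zeta+\zeta')\leq C_N(\sigma A)(\zeta)\,A_-(\zeta')\qquad\text{if }|\zeta'|\leq|\zeta|,\quad\sigma\in\{1,\ \Gamma,\ k_0,\ |\zeta|_*^{-1}\}.
\end{equation}

\subsection{Local norms}
Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_{j\in\Z}\chi(\cdot-j)=1$, and let $\chi_j(x)=\chi(\delta^2x-j)$. Let $\gamma_j,T_j,\lambda_j$ be the values of $\gamma,T,\lambda$ at $x_j=j\delta^{-2}$. By \eqref{eq:data} and Cauchy's estimate, on the complex disc $|x-x_j|<6\delta^{-2}$ we have
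\begin{equation}\label{eq:slow}
\frac\gamma{\gamma_j},\ \frac T{T_j},\ \frac\lambda{\lambda_j}=1+O(\delta),\qquad \del\lambda=O(\delta^2),\qquad \norm{g(x)-g(x_j)}_1=O(\delta).
\end{equation}
We use the local coordinate $y=y_j(x)=(v(x_j)-v(x))/\gamma_j$, and write $\mathcal F_jf(\zeta)=\frac1{2\pi}\int fe^{-\ii\zeta y}dy$. Any two of the coordinates $y_j$ are affine functions of each other.

To a function $f(t,x,\phi)$ we associate the formal Taylor series of $f(t,x+\lambda z,\phi)$,
\[
f^\sharp=\sum_{n\geq0}f_{[n]}z^n,\qquad f_{[n]}=\frac{\lambda(T(t,x))^n}{n!}\,\del^nf.
\]
Then
\begin{equation}\label{eq:sharp}
(f_1f_2)^\sharp=f_1^\sharp f_2^\sharp,\qquad \del(f^\sharp)=(1+z\del\lambda)(\del f)^\sharp,\qquad z\del_zf^\sharp=\lambda z(\del f)^\sharp.
\end{equation}
For a weight $W(T,\zeta)\geq0$ and a fixed time, define
\[
\norm f_{j,W}=\norm{f^\sharp}_{j,W}=\sum_{n\geq0}\int_\R W(T_j,\zeta)\,\norm{\mathcal F_j(\chi_jf_{[n]})(\zeta)}_{L^\infty(\T)}\,d\zeta.
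\]
The same formula defines the norm of any formal series in $z$. We write $\norm\cdot_{j,W,1}$ when $L^\infty(\T)$ is replaced by $L^1(\T)$. An index $j*$ denotes the sum over the indices $j-1,j,j+1$.

A positive weight is \emph{admissible} if
\[
W(T,\zeta+\zeta')\leq C_NW(T,\zeta)(1+|\zeta'|/\delta)^{C_N},\qquad W(T_{j\pm1},\gamma_{j\pm1}\xi)\leq C_NW(T_j,\gamma_j\xi).
\]
The weights $T,\lambda,|\zeta|_*,k_0,k,\sd,A$ are admissible, and so are their sums, products, quotients, and minima. For $A$, this is Lemma~\ref{lem:weight}(a,b). For $\sd$, use \eqref{eq:d} and $|l|+|\gamma_j\xi+lT_j|\sim|l|+\gamma_j|\xi+lt|$.

A \emph{coefficient of size $M$} is a holomorphic function $\fc(x,z)$ on $\{|x-x_j|<4\delta^{-2},\ |z|<2\}$ that is bounded by $M$. It may depend on $t$ and $j$, and we identify it with its Taylor series in $z$. Since $\lambda=O(\delta^{-1})$, the bounds in \eqref{eq:slow} hold on this set both at $x$ and at $x+\lambda z$.

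\begin{lemma}\label{lem:loc}
Let $W$ be admissible.
\begin{enumerate}
\item[(a)] If $\fc$ has size $M$, then $\norm{\fc f^\sharp}_{j,W}\leq C_NM\norm{f^\sharp}_{j,W}$. This holds for every formal series, also in the $L^1$ norms, and also modulo any power of $z$. If $\fc$ is $L^1(\T)$-valued, it holds with $\norm\cdot_{j,W,1}$ on the left.
\item[(b)] If $\chi_j$ is replaced by $\chi_{j*}$ in the definition of $\norm f_{j,W}$, the result is at most $C_N\norm f_{j*,W}$. If it is replaced by $\del_y\chi_j$, the result is at most $C_N\delta^2\norm f_{j*,W}$.
\item[(c)] $\norm{\del f}_{j,W}+(\eps+\delta)\norm f_{j,W}\leq2\norm f_{j*,kW}$.
\item[(d)] $\norm f_{j,\lambda|\zeta|W}\leq2\norm{z\del_zf^\sharp}_{j,W}+C_N\delta^2\lambda_j\norm f_{j*,W}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Multiply the $n$-th Taylor coefficient of $\fc$ by a cutoff equal to $1$ on $\operatorname{supp}\chi_j$. As a function of $\delta^2y$, the product has bounded support, and its $i$-th derivative is at most $C_i2^{-n}M$. Its Fourier transform therefore has integral at most $C_N2^{-n}M$ against $(1+|\zeta|/\delta)^{C_N}$. Apply Young's inequality in $\zeta$ and $n$.

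(b) The first claim follows from the second condition of admissibility and an affine change of $y$. For the second, write $\del_y\chi_j=(\del_y\chi_j)\chi_{j*}$ and argue as in (a).

(c), (d) By \eqref{eq:sharp}, $(\del f)^\sharp=\fc\,\del_yf^\sharp$ with $\fc=1+O(\delta)$. By (a), both $\fc$ and $1/\fc$ act with norm at most $1+C_N\delta$. By (b), $\norm{\del_yf^\sharp}_{j,W}$ and $\norm f_{j,|\zeta|W}$ differ by at most $C_N\delta^2\norm f_{j*,W}$. This gives (c), because $k\geq\delta$. The last identity in \eqref{eq:sharp} then gives (d).
\end{proof}

As in this proof, a coefficient $\fc_0+O(\delta)$ with $\fc_0$ independent of $(x,z)$ acts with norm at most $\norm{\fc_0}+C_N\delta$. This is how we obtain constants independent of $N$. For example,
\begin{equation}\label{eq:g}
\norm{gf}_{j,W,1}\leq2K\norm f_{j,W},\qquad\text{while}\qquad \norm g_{j,W,1}\leq C_N\norm g\,W(T_j,0).
\end{equation}
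Terms from neighboring windows are absorbed by the next lemma.

\begin{lemma}\label{lem:abs}
Suppose that $n_j,f_j\geq0$ satisfy $n_j\leq f_j+C_N\delta\,n_{j*}$, and that $\sup_jn_jC_N^{-|j|}<\infty$. Then $n_j\leq2\sum_i4^{-|i-j|}f_i$.
\end{lemma}
\begin{proof}
Iterate the inequality. After $n$ steps, the remainder is at most $(3C_N\delta)^n\max_{|i-j|\leq n}n_i$, which tends to $0$. The coefficient of $f_i$ is at most $\sum_{n\geq|i-j|}(3C_N\delta)^n$.
\end{proof}

\subsection{Product properties}
All functions below are smooth in $x$, and their $x$-derivatives are continuous in $(t,x)$ with values in $C(\T)$. Time integrals of $\norm\cdot_{j,W}$ are written in the variable $T=T_j$.

\begin{definition}\label{def:spaces}
Let
\begin{align*}
\norm f_\cA&=\sup_j\Big(\sup_t\norm f_{j,A}+\int_1^\infty\norm f_{j,(\Gamma+\lambda k_0)A}\frac{dT}T\Big),& [f]&=\sup_j\int_1^\infty\norm f_{j,\Gamma A}\frac{dT}T,\\
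\norm f_\cB&=\sup_j\int_1^\infty\norm f_{j,kA}\frac{dT}T,& \norm f_\cE&=\sup_{j,t}\frac1{\lambda_j}\norm f_{j,A_-},\\
\norm f_\cC&=\sup_{j,t}\frac1{T_j\lambda_j}\int_1^{T_j}\norm f_{j,A_-}\,dT.
\end{align*}
We write $\cA_1$ and $[\,\cdot\,]_1$ for the versions with $L^1(\T)$ in place of $C(\T)$. Finally, $\cV=\cB\cap\cC\cap\cE$, and
\[
\norm\bX=\norm U_\cV+\norm H_\cV+\norm p_{\cB\cap\cE}.
\]
\end{definition}

The space $\cA$ measures the geometry, and the other spaces measure velocities. A function in $\cA$, $\cA_1$, or $\cE$ has a bounded holomorphic extension to each disc of radius $\lambda$ about a real point $x$. These three spaces, as well as $\cB\cap\cE$ and $\cV$, are complete by Fatou's lemma. Complex conjugation is an isometry, since all weights are even in $\zeta$.

\begin{prop}\label{prop:prod}
We have $\norm1_\cA\leq C_N$ and $\norm{f_1f_2}_\cA\leq C_N\norm{f_1}_\cA\norm{f_2}_\cA$. If $\mathcal Y$ is $\cB\cap\cE$ or $\cC$, then
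\[
\norm{fP}_{\mathcal Y}\leq C_N\norm f_\cA\norm P_{\mathcal Y}.
\]
Moreover,
\begin{equation}\label{eq:prodC}
\norm{fP}_\cC\leq C_N\norm P_\cE\,\sup_j\int_1^\infty\norm f_{j,A}\frac{dT}T.
\end{equation}
The product estimates remain true when one factor and the product are measured in $L^1(\T)$.
\end{prop}
\begin{proof}
The bound for $1$ follows from $\norm1_{j,W}\leq C_NW(T_j,0)$. Write $\chi_j(fP)^\sharp=(\chi_jf^\sharp)(\chi_{j*}P^\sharp)$, and split the convolution in $\zeta$ according to which frequency is larger. For $\sigma$ as in \eqref{eq:tameweight}, we get
\[
\norm{fP}_{j,\sigma A}\leq C_N\big(\norm f_{j*,\sigma A}\norm P_{j*,A_-}+\norm f_{j*,A_-}\norm P_{j*,\sigma A}\big).
\]
Neighboring values of $\gamma_j,T_j,\lambda_j$ are comparable, so this gives the bounds in $\cA$, $\cE$, and $\cC$. It also gives \eqref{eq:prodC}, because $T\lambda$ is increasing. For $\cB$, write $k=\eps+k_0$ to obtain
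\[
\norm{fP}_{j,kA}\leq C_N\big(\norm f_{j*,A}\norm P_{j*,kA}+\norm f_{j*,\lambda k_0A}\norm P_\cE\big),
\]
and integrate in time.
\end{proof}

\section{Invertibility of the Linear Operators}\label{sec:4}
\subsection{The inverse of $\cL$}
For a bounded function $f(x)$ and $l\neq0$, the only bounded solution of $\cL(U_le^{\ii l\phi})=fe^{\ii l\phi}$ is
\begin{equation}\label{eq:Linv}
U_l(x)=\int_{-\operatorname{sgn}(l)\infty}^xe^{-(l+\eps)(x-x')+\ii lt(v(x)-v(x'))}\,\frac{\gamma(x')}{\gamma(x)}\,f(x')\,dx'.
\end{equation}
This defines $\cL^{-1}$ mode by mode. The assumption $m\geq3$ enters here: it ensures that $l+\eps$ has the sign of $l$ and that $|l+\eps|\geq|l|/3$.

We first freeze the coefficients. At a fixed frequency $\zeta$, the operator is then an ordinary differential operator in $\phi$. This is why $L^1$ data are enough.

\begin{lemma}\label{lem:frozen}
On functions of mean zero, the operator $\cL_\zeta=\ii\zeta+\eps+(T-1-\ii)\del_\phi$ satisfies
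\[
\norm{\cL_\zeta^{-1}}_{L^1\to L^\infty}\lesssim1/\sd,\qquad \norm{\del_\phi\cL_\zeta^{-1}}_{L^\infty\to L^\infty}\lesssim\min\{1,|\zeta|_*/T\}.
\]
\end{lemma}
\begin{proof}
Write $\cL_\zeta=(T-1-\ii)(\del_\phi+\varpi)$, and let $\Delta=\min_{l\neq0}|\ii l+\varpi|$. The eigenvalue on $e^{\ii l\phi}$ is $l+\eps+\ii(\zeta+lT-l)$, whose modulus is $\gtrsim|l|+|\zeta+lT|$. Taking the minimizing $l$, we find $T\Delta\gtrsim\sd$ and $|\varpi|\leq|l|+\Delta\lesssim T\Delta$.

The inverse of $\del_\phi+\varpi$ is convolution with $\mathsf k(\phi)=e^{-\varpi\phi}/(1-e^{-2\pi\varpi})$, $0<\phi<2\pi$, and we may subtract any constant from $\mathsf k$. We claim that $\norm{\mathsf k}_\infty\lesssim1+1/\Delta$ and $\norm{\mathsf k}_1\lesssim1/\Delta$.
\begin{itemize}
\item If $|\varpi|\leq\frac12$, then $\Delta\sim1$, and $\mathsf k-1/(2\pi\varpi)$ is bounded.
\item If $|\varpi|>\frac12$ and $|\Re\varpi|\leq1$, then $|1-e^{-2\pi\varpi}|\gtrsim\Delta$.
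\item If $|\Re\varpi|>1$, then $\norm{\mathsf k}_\infty\lesssim1$ and $\norm{\mathsf k}_1\lesssim1/|\Re\varpi|\lesssim1/\Delta$.
\end{itemize}
The first operator norm is therefore $\lesssim1/T+1/(T\Delta)\lesssim1/\sd$. Since $\del_\phi(\del_\phi+\varpi)^{-1}=1-\varpi(\del_\phi+\varpi)^{-1}$, the second is $\lesssim1/T+|\varpi|/(T\Delta)\lesssim1/T+\min\{1,|\varpi|\}$. Finally, $|\varpi|\lesssim|\zeta|_*/T$.
\end{proof}

\begin{prop}\label{prop:ell}
If $F\in\cA_1$ has mean zero and $P\in\cB\cap\cE$, then
\[
\norm{\cL^{-1}(F+\del_\phi P)}_\cV\leq C\big([F]_1+\delta\norm F_{\cA_1}+\norm P_{\cB\cap\cE}\big).
\]
Moreover, $\norm{\cL^{-1}g}_\cV\leq C_N\delta$.
\end{prop}
\begin{proof}
Let $U=\cL^{-1}(F+\del_\phi P)$. We first show that, at each time and for admissible $W$,
\begin{equation}\label{eq:ell}
\norm U_{j,W}\leq C\sum_i4^{-|i-j|}\Big(\norm F_{i,W/\sd,1}+\norm P_{i,W\min\{1,|\zeta|_*/T\}}\Big).
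\end{equation}
Fej\'er means in $\phi$ commute with $\cL^{-1}$ and do not increase the norms. By Fatou's lemma, we may thus assume that $F$ and $P$ are trigonometric polynomials. We also work modulo $z^{n_0+1}$, and let $n_0\to\infty$ at the end. Then $U$ is bounded by \eqref{eq:Linv}, and the equation shows that $T^{-n}\del^nU$ is bounded for each $n$. So the truncated norm $\norm U_{j,W}$ is at most a constant times $W(T_j,0)(2+\log T_j)^{n_0}T_j^{C_N}$. Since $T_j\leq T_0e^{\delta|j|}$, the growth condition of Lemma~\ref{lem:abs} holds.

Apply $\sharp$ to the equation and multiply by $\fc=(\gamma_j/\gamma)(1+z\del\lambda)=1+O(\delta)$. The term $\del U$ becomes $\del_yU^\sharp$. The only unbounded coefficient becomes
\[
\fc\,t\gamma^\sharp=t\gamma_j+\frac{\gamma_j}\gamma\,\del\Psi,\qquad \Psi\triangleq t\int_x^{x+\lambda z}\gamma(x')\,dx'=\frac z\delta(2+\log T)\Big(1-\frac1T\Big)+O(\delta^3|T\lambda^2|).
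\]
The first term of $\Psi$ has $x$-derivative $O(\delta^2)$, because $\del T=(T-1)\kappa$. The remainder is holomorphic and $O(\delta)$ for $|x-x_j|<5\delta^{-2}$, so its derivative is $O(\delta^3)$. Thus $\del\Psi$ has size $O(\delta^2)$, and
\[
\big(\del_y+\eps+(t\gamma_j-\ii)\del_\phi\big)U^\sharp=\fc F^\sharp+\del_\phi(\fc P^\sharp)+\fc_1U^\sharp+\del_\phi(\fc_2U^\sharp),
\]
where $\fc_1$ and $\fc_2$ have size $O(\delta)$. Multiply by $\chi_j$, apply $\mathcal F_j$, and use Lemma~\ref{lem:frozen} and Lemma~\ref{lem:loc}(a,b). The result is
\[
\norm U_{j,W}\leq C\norm F_{j,W/\sd,1}+C\norm P_{j,W\min\{1,|\zeta|_*/T\}}+C_N\delta\norm U_{j*,W}.
\]
Lemma~\ref{lem:abs} now gives \eqref{eq:ell}.

We may integrate \eqref{eq:ell} in time term by term, because $\gamma_i/\gamma_j$, $T_i/T_j$, and $\lambda_i/\lambda_j$ are $e^{O(\delta|i-j|)}$. The choice $W=kA$ gives the bound in $\cB$, since $k/\sd\leq\Gamma$. Next take $W=A_-$. By \eqref{eq:d}, $A_-/\sd\leq A/T$, and we have $(2+\log T)/(T\lambda)=\delta$. So $F$ contributes at most $C\delta\norm F_{\cA_1}$ to the norms in $\cE$ and $\cC$. The function $P$ contributes $C\norm P_\cE$ to the first. It contributes $C\norm P_\cB$ to the second, because $A_-|\zeta|_*/T=A/T$ and $1/(T\lambda)\leq\delta\leq k$.

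For $F=g$ and $P=0$, \eqref{eq:g} and \eqref{eq:data} give $\norm g_{\cA_1}\leq C_N$ and $\norm g_{j,kA/\sd,1}\leq C_N\delta/T_j$. This proves the second assertion.

It remains to check that $U$ is continuous. The equation gives
\begin{equation}\label{eq:Ucont}
(t\gamma-\ii)U=P_{\neq}+\del_\phi^{-1}F-\del_\phi^{-1}\del_\kappa U.
\end{equation}
The function $\del_\kappa U$ is bounded, and its Fourier coefficients are continuous in $(t,x)$. So the Fourier series of the last term converges uniformly, and $U$ is continuous. Its $x$-derivatives are then continuous by Vitali's theorem.
\end{proof}

\subsection{The inverses of $\cD$ and $\cD+1$}
The factor $N$ in the next estimate is what allows $g$ to be large.

\begin{prop}\label{prop:time}
Let $P\in\cB\cap\cE$, $\iota\in\{0,1\}$, and $f=(\cD+\iota)^{-1}P$. Let $f'$ be any of $\del f$, $\eps f$, $\delta f$. Then
\[
\norm{f'}_\cA+N[f']\leq C\norm P_\cB.
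\]
If $\iota=1$, then also
\[
\norm f_\cB+\sup_j\int_1^\infty\norm{f'}_{j,A}\frac{dT}T\leq C\norm P_\cB,\qquad \norm f_\cE\leq C\norm P_\cC.
\]
\end{prop}
\begin{proof}
Since $\lambda$ decreases in time, the integral formula shows that $f$ is holomorphic and bounded on the discs of radius $\lambda$. To make all quantities finite, we restrict to $t\leq t_0$, and we multiply $\lambda$ in the definition of $\sharp$ by a constant slightly less than $1$. Lemma~\ref{lem:loc} is unaffected. By Cauchy's estimates, the local norms below are then at most a constant times $T_j^{C_N}$, as Lemma~\ref{lem:abs} requires. Both modifications are removed at the end by monotone convergence.

We have $\del_t(f^\sharp)=(\del_tf)^\sharp+(\del_t\lambda/\lambda)\,z\del_zf^\sharp$. Hence
\[
T_j\del_{T_j}f^\sharp+\fc_1\,z\del_zf^\sharp=\fc_2(P^\sharp-\iota f^\sharp),\qquad \fc_1=\frac{1+\log T_j}{2+\log T_j}+O(\delta),\quad \fc_2=1+O(\delta).
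\]
The constant part of $\fc_1$ is at least $\frac12$, and $\chi_j$ and $y_j$ do not depend on time. For $W=kA$ or $W=A_-$, Lemma~\ref{lem:loc}(a) and Lemma~\ref{lem:weight}(c) therefore give
\[
T\frac d{dT}\norm f_{j,W}+\frac\iota2\norm f_{j,W}+\frac13\norm{z\del_zf^\sharp}_{j,W}+\frac N{C_0}\norm f_{j,\Gamma W}\leq2\norm P_{j,W}+C_0N\delta\norm f_{j,\lambda|\zeta|W}.
\]
By Lemma~\ref{lem:loc}(d), it follows that
\begin{equation}\label{eq:energy}
T\frac d{dT}\norm f_{j,W}+\frac\iota2\norm f_{j,W}+\frac18\norm f_{j,\lambda|\zeta|W}+\frac N{C_0}\norm f_{j,\Gamma W}\leq2\norm P_{j,W}+C_N\delta^2\lambda_j\norm f_{j*,W}.
\end{equation}

Take $W=kA$ and integrate against $dT/T$, recalling that $\int\delta\lambda\,dT/T=3$. The numbers $n_j=\sup_t\norm f_{j,kA}$ satisfy $n_j\leq2\norm P_\cB+C_N\delta\,n_{j*}$. So $n_j\leq C\norm P_\cB$ by Lemma~\ref{lem:abs}. The same bound follows for the integrals of the other terms on the left of \eqref{eq:energy}, and for the integral of $\norm f_{j,\lambda\delta kA}$. With Lemma~\ref{lem:loc}(c), this proves all the estimates except the last.

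For the last one, note that $\cD(Tf)=TP$ when $\iota=1$. Apply \eqref{eq:energy} to $Tf$, with $\iota=0$ and $W=A_-$. Since $T\lambda$ is increasing, the numbers $n_j=\sup_t\norm{Tf}_{j,A_-}/(T_j\lambda_j)$ satisfy $n_j\leq C\norm P_\cC+C_N\delta\,n_{j*}$. Lemma~\ref{lem:abs} and \eqref{eq:slow} finish the proof.
\end{proof}

\section{Proof of Main Results}\label{sec:5}
\subsection{Nonlinear analysis: proof of Theorem~\ref{thm:fix}}
Write $\mathcal T(\bX)=(U',H',p')$, and work on the ball $\norm\bX\leq\delta^{1/2}$. We call a function of $\bX$ \emph{negligible} in a space if it vanishes at $\bX=0$ and has Lipschitz constant at most $C_N\delta^{1/2}$ into that space.

The vector
\[
\Xi=\big(\del b,\ \eps b,\ \delta b,\ \eps\av b,\ L,\ \eps\del_\phi^{-1}L,\ \del_\kappa h\big)
\]
depends linearly on $\bX$. Note that $L=(\del+\eps+\del T/T)c$, and that $\del T/T$ and $\kappa$ are $O(\delta^3)$. Proposition~\ref{prop:time} gives
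\begin{equation}\label{eq:Xi}
\norm\Xi_\cA+N[\Xi]\leq C\norm\bX,\qquad \sup_j\int_1^\infty\norm\xi_{j,A}\frac{dT}T\leq C\norm\bX,\qquad \norm h_{\cB\cap\cE}\leq C\norm H_\cV,
\end{equation}
where $\xi$ is any of the last three entries of $\Xi$. Since $\cA$ is an algebra, a fixed analytic function of $\Xi$ is a $C_N$-Lipschitz map of $\bX$ into $\cA$.

\smallskip\noindent\textit{Step 1: the component $p'$.} Both $Jw-Y-q$ and $\cN$ have the form $f_1(\Xi)Y+f_2(\Xi)q$, where $f_1,f_2$ are analytic and vanish at $0$. By Proposition~\ref{prop:prod}, they are negligible in $\cB\cap\cE$. In particular,
\begin{equation}\label{eq:p'}
p'=h+\Re U+\Im U+\text{negligible}.
\end{equation}

\noindent\textit{Step 2: the component $U'$.} Let $\tilde b=(\eps+\delta)b$ and $\sigma=\eps^{-1}\log(1+\eps b)$. Then
\[
G=\frac{\gamma(x+\sigma)}{\gamma(x)}\big(g(x+\sigma)-1\big)-\eps\int_0^\sigma\frac{\gamma(x+\sigma')}{\gamma(x)}\,d\sigma'.
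\]
If $\tilde b$ is a complex number with $|\tilde b|\leq\frac12$, then $|\sigma|\leq1/(\eps+\delta)$. By \eqref{eq:data} and Cauchy's estimates,
\[
G=g-1-\log(1+\eps b)+\sum_{n\geq1}G_n(x,\phi)\,\tilde b^n,\qquad \norm{G_n(x)}_1\leq C\delta^22^n\quad\text{for }|x-x_j|<5\delta^{-2}.
\]
The series converges for almost every $\phi$, so it remains valid when $b$ depends on $\phi$. Therefore
\[
F=g+F_1+F_2,\qquad F_1=(g-1)(\del+\eps)b-\eps b+\eps a+L,
\]
where $F_2=\eps b-J\log(1+\eps b)+J\sum_nG_n\tilde b^n$ is negligible in $\cA_1$. The term $F_1$ is linear in $\bX$. By \eqref{eq:g} and \eqref{eq:Xi}, $\norm{F_1}_{\cA_1}+N[F_1]_1\leq C\norm\bX$. Proposition~\ref{prop:ell} shows that
\begin{equation}\label{eq:U'}
U'=\cL^{-1}g+\mathcal K\bX+\text{negligible},\qquad \mathcal K\text{ linear},\quad\norm{\mathcal K\bX}_\cV\leq\frac CN\norm\bX.
\end{equation}

\noindent\textit{Step 3: the component $H'$.} The coefficient of $h$ in $w$ is $R/(R^2+2RL+2L^2)$. It equals $(1+\eps\av b)^{-1}$ plus multiples of $L$ and $\eps\del_\phi^{-1}L$ by analytic functions of $\Xi$. The first term does not depend on $\phi$, so it drops out of $\av{F_{\neq}w}$. Hence
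\[
H'=\av{g(\Re U+\Im U)}+\av{f_1\Re U+f_2\Im U}+\sum_\xi\av{f_\xi\,\xi h}.
\]
Here $\xi$ runs over the last three entries of $\Xi$. The maps $f_1,f_2,f_\xi$ are $C_N$-Lipschitz into $\cA_1$ and bounded by $C_N$, and $f_1,f_2$ vanish at $\bX=0$. By Proposition~\ref{prop:prod}, the last two terms are negligible in $\cV$. For the $\cC$ norm of $\xi h$, we use \eqref{eq:prodC} and \eqref{eq:Xi}. By \eqref{eq:g},
\begin{equation}\label{eq:H'}
H'=\mathcal K'U+\text{negligible},\qquad \mathcal K'\text{ linear},\quad\norm{\mathcal K'U}_\cV\leq C\norm U_\cV.
\end{equation}

\noindent\textit{Step 4: contraction.} Apart from $\mathcal K$, the linear parts of \eqref{eq:p'}--\eqref{eq:H'} are strictly triangular, with bounds independent of $N$. In the equivalent norm $\norm U_\cV+\tau\norm H_\cV+\tau^2\norm p_{\cB\cap\cE}$, $0<\tau<1$, the Lipschitz constant of $\mathcal T$ is thus at most
\[
C\tau+\frac{C}{N\tau^2}+\frac{C_N\delta^{1/2}}{\tau^2}.
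\]
Choose $\tau$, then $N$, then $\delta$, so that this is at most $\frac12$. Since $\mathcal T(0)=(\cL^{-1}g,0,0)$ has norm at most $C_N\delta\ll\delta^{1/2}$, the iterates $\mathcal T^n(0)$ stay in the ball. The theorem follows from the contraction principle.\qed

\subsection{Recovering the original coordinates}
Let $\bX$ be the fixed point. Then $R-1$, $J-1$, $L$, $\del L$, and $\eps b$ are at most $C_N\delta$ in modulus, and $|a|+|b|\leq C_N$.

\begin{lemma}\label{lem:onshell}
We have $a=b-Tc$, and equations \eqref{eq:div} and \eqref{eq:curl} hold.
\end{lemma}
\begin{proof}
At the fixed point, $p=Jw$, and \eqref{eq:U} and \eqref{eq:H} hold. So \eqref{eq:div} holds, which means that $\del_\phi(b-Tc)=L=\del_\phi a$. The means of $b-Tc$ and $a$ also agree. Hence $a=b-Tc$, and all the computations of Section~\ref{sec:2} apply.

By \eqref{eq:kelvin} and \eqref{eq:H}, the $C^1$ function $E=h-\av\Phi$ satisfies
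\[
\cD E=\av w\,\del_\kappa E,\qquad E(t=0)=0.
\]
The characteristics have speed at most $C_N\delta\lambda\gamma/T$. By \eqref{eq:slow}, they move a total distance of at most $C_N\ll\delta^{-2}$. Each of them thus reaches $t=0$, and $E\equiv0$. This gives the mean of \eqref{eq:curl}.
\end{proof}

From now on $N$ and $\delta$ are fixed, so all constants depend only on $K$.

\begin{prop}\label{prop:weak}
Formulas \eqref{eq:coord} and \eqref{eq:vel} define a weak solution $u$, with
\begin{equation}\label{eq:ubound}
|u-\Omega(r)\bx^\perp|\leq Cr\gamma(r).
\end{equation}
Its vorticity is $\omega_0$ transported by an area-preserving flow of $u$.
\end{prop}
\begin{proof}
The function $a$ is $C^1$, because $\del_\phi a=L$. At fixed $\Theta$, the function $s$ has positive derivative in $x$ by \eqref{eq:ds}, and $|s-x|\leq C$. So $(x,\phi)\mapsto(s,\vartheta)$ is a $C^1$ diffeomorphism of $\R\times\T$. Similarly, $(x,\phi)\mapsto(s_0,\phi)$ is a homeomorphism that is a diffeomorphism on each line of constant $\phi$. Both maps send $e^{\eps x}J\,dx\,d\phi$ to the area measure.

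Thus $(s_0,\phi)\mapsto(s,\vartheta)$ lifts to a continuous family of area-preserving homeomorphisms $X_t$ of $\R^2\setminus\{0\}$, with $X_0=\mathrm{id}$. They change $r$ by a bounded factor. Their trajectories are integral curves of the continuous field $u$ given by \eqref{eq:vel}, which satisfies \eqref{eq:ubound}. Since area is preserved, $\nabla\cdot u=0$ away from the origin. The identity $\int\eta\,du^\flat=-\int d\eta\wedge u^\flat$, for $\eta\in C^1_c$, is invariant under $C^1$ changes of variables. So \eqref{eq:curl} says that the curl of $u$ is $\omega=\omega_0\circ X_t^{-1}\in L^1_\loc$ away from the origin.

Near the origin, $|u|=O(r^{1-\alpha})$ with $\alpha<2$, uniformly in $t$. Hence the identities for the divergence and the curl hold on $\R^2$, and $u\in C([0,\infty);L^2_\loc)$.

Let $\eta\in C_c^\infty(\R^2)$ be constant near $0$. Then
\[
\frac d{dt}\int u\cdot\nabla^\perp\eta=-\frac d{dt}\int\omega_0\,\eta\circ X_t=-\int\omega\,u\cdot\nabla\eta=\int(u\otimes u):\nabla\nabla^\perp\eta.
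\]
The last step uses $\nabla\cdot(u\otimes u)=\omega u^\perp+\frac12\nabla|u|^2$, which follows by mollification where $u$ is continuous and $\omega$ is locally integrable.

For general $\eta$, both sides of \eqref{eq:weak} are unchanged if we average $\eta$ over rotations by $2\pi/m$. So we may assume $\nabla\eta(0)=0$. Cutting off $\eta-\eta(0)$ in a small disc gives functions that are constant near $0$ and have uniformly bounded second derivatives. Dominated convergence then gives the time-integrated form of \eqref{eq:weak}.
\end{proof}

\subsection{Inviscid damping and roll-up}
Let $\ell=(2+\log T)/T$. Write $f=O_n(M)$ if $|\del^if|\lesssim M$ for $0\leq i\leq n$. Since $A_-\geq|\zeta|_*^{10}$, the bounds in $\cE$ show that $Y,Z,h,c,p,q,w,\nu$ are $O_{10}(\ell)$. Hence $L=O_9(\ell)$. The bounds in $\cA$ and $\cA_1$ show that $b,R,J$ are $O_{10}(1)$, and that $F=O_{10}(1)$ in $L^1(\T)$.

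We now remove the logarithm. Equations \eqref{eq:div} and \eqref{eq:curl} give
\begin{equation}\label{eq:boot}
Tq=p_{\neq}+\del_\phi^{-1}(L-\del_\kappa q),\qquad TY_{\neq}=\del_\phi^{-1}F_{\neq}+Z_{\neq}-\del_\phi^{-1}\del_\kappa Y_{\neq}.
\end{equation}
The first identity shows that $q=O_9(\ell/T)$. So $Tc=\int_0^t\gamma q\,dt'=O_9(1)$, and both $L$ and $a_{\neq}$ are $O_8(1/T)$. The second identity and \eqref{eq:YZ} then give
\[
w=\frac1{\av R}\Big(h+\frac1T\del_\phi^{-1}F_{\neq}\Big)+O_8(\ell/T).
\]
Since $\av{F_{\neq}\,\del_\phi^{-1}F_{\neq}}=0$, equation \eqref{eq:H} yields $H=O_8(\ell^2)$. Thus $Th=\int_0^t\gamma H\,dt'=O_8(1)$. It follows that $w$ and $p$ are $O_8(1/T)$. Returning to \eqref{eq:boot} and \eqref{eq:vel}, we get
\begin{equation}\label{eq:rates}
|w|\lesssim T^{-1},\qquad |q|+|\nu|\lesssim T^{-2}.
\end{equation}

Since $\cD b=p$, there is a function $a_\infty(x)$ with $a=\av b+a_{\neq}=a_\infty+O_8(1/T)$. Define
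\[
S(x)=x+\eps^{-1}\log(1+\eps a_\infty(x)),\qquad v_\infty=v\circ S^{-1},\qquad \Omega_\infty(r)=\frac1mv_\infty(m\log r).
\]
Here $S'=\lim_{t\to\infty}\av J/\av R\in[\frac12,2]$, so $S$ is invertible and $\Omega_\infty$ is strictly decreasing. We have $s=S(x)+O(1/T)$, and therefore
\[
|v(x)-v_\infty(s)|\lesssim\gamma(x)/T.
\]
Also $\gamma(x)\sim\gamma(s)$, $u^\theta=r\dot\vartheta/m$, and $u^r=r\dot s/m$. So \eqref{eq:vel} and \eqref{eq:rates} prove \eqref{eq:damp}.

The image of a ray is a curve of constant $\phi$. Along it, $s$ is a real-analytic function of $x$, and $\del s=1+\del a/R\in[\frac12,2]$. So the curve is a real-analytic graph over $r$. On it,
\[
|\vartheta-\phi-tv_\infty(s)|\leq t|v(x)-v_\infty(s)|+|s-x|\leq C.
\]
This proves the first two assertions of the Main Theorem when $g$ takes values in $L^1$.

\subsection{Dependence on the data, and measures}\label{subsec:meas}
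A \emph{reparametrization} is an increasing homeomorphism $\varphi$ of $[0,2\pi]$ such that $\varphi$ and $\varphi^{-1}$ are absolutely continuous. The map $F\mapsto\varphi^*F=(F\circ\varphi)\varphi'$ is an isometry of $L^1$. Reparametrizations let us follow a thin layer as it collapses to a sheet.

\begin{prop}\label{prop:cont}
Let $(v_n,g_n)$ be $L^1$-valued data that satisfy the hypotheses of the Main Theorem with the same $K$ and $m$. Suppose that $v_n$ converges locally uniformly to a non-constant function. Suppose also that, for some reparametrizations $\varphi_n$, the functions $\varphi_n'$ and $\varphi_n^*g_n(s)$ converge in $L^1$ for each $s\in\R$. Then $\bX_n\circ\varphi_n$ and $a_n$ converge locally uniformly, and $u_n$ converges in $C([0,\infty);L^2_\loc(\R^2\setminus\{0\}))$.
\end{prop}
\begin{proof}
By \eqref{eq:data} and Vitali's theorem, $\log\gamma_n$ and $\varphi_n^*g_n$ converge locally uniformly in the strip.

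Consider sequences whose $n$-th terms are uniformly bounded in the spaces built from $\gamma_n$. Call such a sequence $f_n$ in $\cA$ or $\cE$ \emph{convergent} if $f_n\circ\varphi_n$ converges locally uniformly. Call a sequence $F_n$ in $\cA_1$ convergent if $\varphi_n^*F_n$ converges in $L^1$, locally uniformly in $(t,x)$. Convergence is preserved by products, by the power series used above, by $\av\cdot$, and by $(\cD+\iota)^{-1}$. It is preserved by $\del$, by Vitali's theorem. The operator $\del_\phi^{-1}$ turns convergence in $\cA_1$ into convergence in $\cA$.

Convergence is also preserved by $(F,P)\mapsto U=\cL^{-1}(F+\del_\phi P)$. Indeed, the Fourier coefficients of $F_n$ and $P_n$ converge boundedly and locally uniformly. By \eqref{eq:Linv}, those of $U_n$ and $\del_\kappa U_n$ converge locally uniformly. Since $\del_\kappa U_n$ is bounded, the last term in \eqref{eq:Ucont} converges locally uniformly. As $\varphi_n$ converges uniformly, it still does so after composition with $\varphi_n$.

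By induction, each iterate $\mathcal T_n^i(0)$ is convergent as $n\to\infty$. The estimate in Theorem~\ref{thm:fix} is uniform in $n$, so $\bX_n$ is convergent, and so are the quantities derived from it. Since $\del_\phi a_n=L_n$ is bounded, $a_n$ itself converges locally uniformly.

Let $t_n\to t$. Writing $\int u_n(t_n)\cdot\eta$ in the variables $(x,\varphi_n^{-1}(\phi))$, we see that $u_n(t_n)$ converges weakly away from the origin, to a limit that depends only on $t$. These fields are divergence free and locally bounded, and their curls are bounded in $L^1_\loc$. They are therefore precompact in $L^2_\loc(\R^2\setminus\{0\})$, and the convergence is strong.
\end{proof}

\noindent\textit{Construction for measure data.} Let $g$ be measure-valued. Choose a measure $\fn$ on $[0,2\pi)$ of mass $2\pi$, bounded below by a multiple of Lebesgue measure, such that $g(s)\ll\fn$ for all $s$. For instance, normalize $d\phi+\sum_i2^{-i}|g(s_i)|$, where the points $s_i$ are dense in the strip. Let $\varphi$ be the nondecreasing Lipschitz map of $[0,2\pi]$ onto itself that pushes Lebesgue measure to $\fn$. Put
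\[
\tilde g(s)=\frac{dg(s)}{d\fn}\circ\varphi,\qquad \varphi_n=\Big(1-\frac1n\Big)\varphi+\frac1n\mathrm{id},\qquad g_n=(\varphi_n^*)^{-1}\tilde g.
\]
Each $g_n$ is holomorphic and $L^1$-valued, with mean zero and the same norm as $g$. Proposition~\ref{prop:cont} applies with $v_n=v$. By \eqref{eq:ubound}, $u_n$ converges in $C([0,\infty);L^2_\loc(\R^2))$. The limit $u$ is a weak solution with initial vorticity $\omega_0$.

The bound $|a_n-a_{n,\infty}|\lesssim1/T$ is uniform in $n$, so $\Omega_{n,\infty}$ converges locally uniformly. Hence \eqref{eq:damp}, \eqref{eq:ubound}, and the description of the curves $\Sigma_t(\theta_0)$ pass to the limit. In the variables $(x,\sigma)$ with $\phi=\varphi_n(\sigma)$, the density of $\omega_n(t)$ converges in $L^1_\loc$ to $e^{\eps x}J\,\frac{d\omega_0}{d\fn}(s_0,\varphi(\sigma))$. The position of the point $(x,\sigma)$ converges to a point on the curve labeled by $\varphi(\sigma)$. This proves the assertion about supports.

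\smallskip\noindent\textit{Independence of $\fn$.} Any two choices are dominated by their average, so it suffices to compare $\fn^1\ll\fn^2$. Let $\psi(\sigma)=\int_0^\sigma\frac{d\fn^1}{d\fn^2}\circ\varphi^2$. Then $\varphi^2=\varphi^1\circ\psi$ and $\tilde g^2=\psi^*\tilde g^1$. Put $\psi_n=(1-\frac1n)\psi+\frac1n\mathrm{id}$. We have $\psi_n^*F\to\psi^*F$ in $L^1$ for continuous $F$, and hence for all $F\in L^1$. So Proposition~\ref{prop:cont} applies to the sequence that alternates between $(g_n^1,\varphi_n^1\circ\psi_n)$ and $(g_n^2,\varphi_n^2)$. The two limits therefore agree. For $L^1$-valued $g$, the choice $\fn=d\phi$ gives back the solution of Proposition~\ref{prop:weak}.

\begin{cor}\label{cor:cont}
Let $(v_i,g_i)$ and $(v,g)$ satisfy the hypotheses of the Main Theorem with the same $K$ and $m$. If $v_i\to v$ locally uniformly and $g_i(s)\to g(s)$ in total variation for each $s\in\R$, then $u_i\to u$ in $C([0,\infty);L^2_\loc(\R^2\setminus\{0\}))$.
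\end{cor}
\begin{proof}
Use one measure $\fn$ for all the data, so that $\tilde g_i(s)\to\tilde g(s)$ in $L^1$. Fix a metric for the stated topology. Choose $n_i\geq i$ such that the $n_i$-th approximation of $u_i$ is within distance $1/i$ of $u_i$. Apply Proposition~\ref{prop:cont} to the sequence that alternates between these approximations and the approximations of $u$.
\end{proof}

\subsection{Convergence to self-similar spirals}
\begin{proof}[End of the proof of the Main Theorem]
For $\tau>0$, let $\omega_0^\tau(\bx)=\tau\,\omega_0(\tau^\mu\bx)$. This datum satisfies \eqref{eq:hyp} with the same $m$, $\varrho$, and $\norm g$. The map \eqref{eq:map} and the formulas \eqref{eq:coord} commute with translations in $x$ and with the scaling $(t,v)\mapsto(t/\tau,\tau v)$. The solution is the limit of the iterates $\mathcal T^n(0)$, and the construction for measures acts only in the angle. So the solution with datum $\omega_0^\tau$ is
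\[
u^\tau(t,\bx)=\tau^{1-\mu}u(\tau t,\tau^\mu\bx).
\]
In particular, a homogeneous datum gives a self-similar solution. For that solution $\Omega_\infty$ is a multiple of $r^{-1/\mu}$, so the curves $\Sigma_t(\theta_0)$ are algebraic spirals.

Suppose now that $r^{1/\mu}\omega_0(r,\cdot)\to\mathring\omega$ as $r\to\infty$, and let $c_0>0$ be the mean of $\mathring\omega$. From the definitions of $\Omega$, $\gamma$, and $g$,
\[
r^{1/\mu}\Omega\to\frac{\mu c_0}{2\mu-1},\qquad r^{1/\mu}\gamma\to\frac{c_0}{2\mu-1},\qquad g(r,\cdot)\to(2\mu-1)\Big(\frac{\mathring\omega}{c_0}-1\Big).
\]
The second limit forces $1/\mu\leq1/\varrho$. So $r^{-1/\mu}\mathring\omega$ is $\varrho$-regular and satisfies \eqref{eq:hyp}. Let $U_*$ be the profile of its solution. By Corollary~\ref{cor:cont}, $u^\tau(1,\cdot)\to U_*$ in $L^2_\loc(\R^2\setminus\{0\})$ as $\tau\to\infty$.

No energy concentrates at the origin. Indeed, by \eqref{eq:ubound}, $|u^\tau|=O(r^{1-1/\mu})$ for $r\geq\tau^{-\mu}$, and the disc $r<\tau^{-\mu}$ carries energy $O(\tau^{2-4\mu})$, with constants independent of $\tau$. This proves \eqref{eq:attr}. The proof for $\tau\to0$ is the same, and there $|u^\tau|=O(r^{1-1/\mu})$ holds for all $r\leq\tau^{-\mu}$.
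\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
On $S_\varrho$ we have $\gamma(r)=2\int_0^1\bar\omega(r\sigma)\,\sigma\,d\sigma-\bar\omega(r)$. Hence
\[
\big|(2\mu-1)r^{1/\mu}\gamma-1\big|\leq\frac{4\mu-1}{8\mu}<\frac12.
\]
By Cauchy's estimate in the variable $\log r$, the datum is $\varrho'$-regular for some $\varrho'=\varrho'(\mu,\varrho)$. Also $\norm g\leq16\mu M$. So \eqref{eq:hyp} holds with $K=16\mu M$ for all large $m$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCV19} J. Bedrossian, M. Coti Zelati, and V. Vicol, Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations. \textit{Ann. PDE} \textbf{5} (2019).

\bibitem{BM15} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. \textit{Publ. Math. IH\'ES} \textbf{122} (2015), 195--300.

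\bibitem{BP92} D. Benedetto and M. Pulvirenti, From vortex layers to vortex sheets. \textit{SIAM J. Appl. Math.} \textbf{52} (1992), 1041--1056.

\bibitem{BC26} T. Binz and M. P. Coiculescu, The stability and uniqueness of the power-law vortex. arXiv:2612.10078.

\bibitem{Cho25} H. Choi, Asymmetric self-similar spiral solutions of 2-D incompressible Euler equations. arXiv preprint, July 2025.

\bibitem{Cho26a} H. Choi, Self-similar solutions of the two-dimensional incompressible Euler equation from large initial data. arXiv:2607.19700.

\bibitem{Cho26b} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653.

\bibitem{Coi26} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655, arXiv:2611.10211.

\bibitem{CZ19} M. Coti Zelati and C. Zillinger, On degenerate circular and shear flows: the point vortex and power law circular flows. \textit{Comm. Partial Differential Equations} \textbf{44} (2019), 110--155.

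\bibitem{DM23} Y. Deng and N. Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces. \textit{Comm. Pure Appl. Math.} \textbf{76} (2023), 2804--2887.

\bibitem{DZ21} Y. Deng and C. Zillinger, Echo chains as a linear mechanism: norm inflation, modified exponents and asymptotics. \textit{Arch. Ration. Mech. Anal.} \textbf{242} (2021), 643--700.

\bibitem{DR88} J. Duchon and R. Robert, Global vortex sheet solutions of Euler equations in the plane. \textit{J. Differ. Equ.} \textbf{73} (1988), 215--224.

\bibitem{Ell13} V. Elling, Algebraic spiral solutions of 2d incompressible Euler. \textit{J. Differ. Equ.} \textbf{255} (2013), 3749--3787.

\bibitem{Ell16} V. Elling, Self-similar 2d Euler solutions with mixed-sign vorticity. \textit{Comm. Math. Phys.} \textbf{348} (2016), 27--68.

\bibitem{GNR21} E. Grenier, T. T. Nguyen, and I. Rodnianski, Landau damping for analytic and Gevrey data. \textit{Math. Res. Lett.} \textbf{28} (2021), 1679--1702.

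\bibitem{GL26} D. Guo and X. Luo, Asymptotic stability of shear flows for 2D Euler equations at Yudovich regularity. arXiv:2603.20065.

\bibitem{HIZ26} S. He, S. Iyer, and W. Zhao, Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary. arXiv:2610.29975.

\bibitem{HQSZa} T. Y. Hou, X. Qin, P. Song, and W. Zhang, Self-similar solutions of the 2D incompressible Euler equations via a Lagrangian construction. arXiv:2610.25783.

\bibitem{HQSZb} T. Y. Hou, X. Qin, P. Song, and W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553.

\bibitem{IJ22a} A. D. Ionescu and H. Jia, Axi-symmetrization near point vortex solutions for the 2D Euler equation. \textit{Comm. Pure Appl. Math.} \textbf{75} (2022), 818--891.

\bibitem{IJ22b} A. D. Ionescu and H. Jia, Linear vortex symmetrization: the spectral density function. \textit{Arch. Ration. Mech. Anal.} \textbf{246} (2022), 61--137.

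\bibitem{IJ23} A. D. Ionescu and H. Jia, Non-linear inviscid damping near monotonic shear flows. \textit{Acta Math.} \textbf{230} (2023), 321--399.

\bibitem{Kad31} H. Kaden, Aufwicklung einer unstabilen Unstetigkeitsfl\"ache. \textit{Ing.-Arch.} \textbf{2} (1931), 140--168.

\bibitem{MZ24} N. Masmoudi and W. Zhao, Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. \textit{Ann. of Math. (2)} \textbf{199} (2024), 1093--1175.

\bibitem{Moo76} D. W. Moore, The stability of an evolving two-dimensional vortex sheet. \textit{Mathematika} \textbf{23} (1976), 35--44.

\bibitem{MV11} C. Mouhot and C. Villani, On Landau damping. \textit{Acta Math.} \textbf{207} (2011), 29--201.

\bibitem{SWZ25} F. Shao, D. Wei, and Z. Zhang, Self-similar algebraic spiral solution of 2-D incompressible Euler equations. \textit{Ann. PDE} \textbf{11} (2025).

\bibitem{SWZ26} F. Shao, D. Wei, and Z. Zhang, Self-similar algebraic spiral vortex sheets of 2-D incompressible Euler equations. \textit{Ann. PDE} \textbf{12} (2026).

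\bibitem{SSBF81} C. Sulem, P.-L. Sulem, C. Bardos, and U. Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability. \textit{Comm. Math. Phys.} \textbf{80} (1981), 485--516.

\bibitem{Yud63} V. I. Yudovich, Non-stationary flow of an ideal incompressible liquid. \textit{USSR Comput. Math. Math. Phys.} \textbf{3} (1963), 1407--1456.
\end{thebibliography}
\end{document}
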